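\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\stab}{Stab}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}

\title[The Choquet--Deny problem]
{The Choquet--Deny problem beyond discrete and connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Choquet--Deny theorem says that a bounded continuous harmonic
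function of a random walk on a locally compact abelian group is
invariant under the steps of the walk. The groups with this property
have been determined among countable groups and among connected Lie
groups.

We characterize them among all locally compact second countable
groups. The only obstruction is a closed subgroup, not necessarily
normal, satisfying a relative form of the infinite conjugacy class
condition. As applications, we classify the Choquet--Deny connected
linear algebraic groups over local fields and show that Choquet--Deny
groups are strongly amenable.

We also answer a question of Jaworski and Raja. The Choquet--Deny
theorem can hold for every adapted measure on a group and fail for a
measure whose support is a subgroup of index two.
\end{abstract}

\maketitle

\section{Introduction}
One of the oldest questions about random walks on groups asks when
their bounded harmonic functions are trivial. Let $\mu$ be a Borel
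probability measure on a locally compact second countable group $G$.
A bounded continuous function $f:G\to\RR$ is \emph{$\mu$-harmonic} if
$$f(x)=\int_G f(xg)\,d\mu(g)\qquad(x\in G).$$
Write $G_\mu$ for the closed subgroup, and $E_\mu$ for the closed
submonoid, generated by $\supp(\mu)$. We call $\mu$ a
\emph{Choquet--Deny measure} if every such $f$ is constant on each
coset $xG_\mu$. Choquet and Deny proved that all measures on an abelian
group are of this kind \cite{CD60}. The Choquet--Deny problem is to
determine the groups to which their theorem extends.

The problem has three customary readings. Call $\mu$ \emph{adapted} if
$G_\mu=G$ and \emph{non-degenerate} if $E_\mu=G$, and consider the
following properties of $G$, each of which implies the next.
\begin{enumerate}[label=(CD\arabic*)]
\item Every probability measure on $G$ is Choquet--Deny.
\item Every adapted probability measure on $G$ is Choquet--Deny.
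\item Every non-degenerate probability measure on $G$ is Choquet--Deny.
\end{enumerate}
Guivarc'h proved (CD1) for nilpotent groups of step two \cite{Gui73}.
For a countable group, each of the three properties is equivalent to
the absence of ICC quotients, that is, of nontrivial quotients in which
every nontrivial conjugacy class is infinite. Sufficiency is due to
Jaworski \cite{Jaw04}, and necessity to Frisch, Hartman, Tamuz and
Vahidi Ferdowsi \cite{FHTV19}. Jaworski and Raja showed that a compactly
generated totally disconnected group of polynomial growth has (CD1)
exactly when it is distal \cite[Theorem~3.6]{JR07}. Recently, B\'enard
and Frisch classified the connected Lie groups with (CD2) \cite{BF26}.
In particular, they showed that it fails for connected nilpotent Lie
groups of step at least four.

These works leave two questions open. The first is to find a
characterization valid for all locally compact groups. The second was
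raised in \cite[Section~3]{JR07}: are (CD1) and (CD2) equivalent? By
\cite[Lemma~4.1]{JR07}, this amounts to asking whether (CD2) passes to
closed subgroups. We answer both.

For $y=(y_1,\ldots,y_r)\in G^r$, let $\Pi(y)$ be the finite set of
products $y_{i_1}\cdots y_{i_k}$ with pairwise distinct indices, taken
in any order. The empty product $1$ is included.

\begin{definition}\label{def:attracting}
Let $E\subseteq G$ be a closed submonoid. A closed subgroup $H\leq G$
is \emph{$E$-attracting} if, for every $r\geq1$ and every compact
$K\subseteq G\setminus H$, there is a dense set of $y\in E^r$ for which
some $b\in E$ satisfies
$$FHF^{-1}\cap K=\emptyset,\qquad\text{where }F=\{1\}\cup b\,\Pi(y).$$
\end{definition}

A proper normal subgroup of a countable group $G$ is $G$-attracting
exactly when the quotient is ICC (Remark~\ref{rem:discrete}). In
general, non-normal subgroups cannot be avoided
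(Remark~\ref{rem:nonnormal}). The characterization reads as follows
(Theorem~\ref{thm:main}).

\begin{theorem}\label{thm:intro-main}
Let $G$ be a locally compact second countable group and $E\subseteq G$
a closed submonoid. All probability measures $\mu$ with $E_\mu=E$ are
Choquet--Deny if and only if all $E$-attracting subgroups contain $E$.
\end{theorem}

Thus (CD3) holds if and only if $G$ has no proper $G$-attracting
subgroup. Letting $E$ range over the closed submonoids which generate a
dense subgroup characterizes (CD2), and letting it range over all closed
submonoids characterizes (CD1). The theorem is a group-theoretic
criterion rather than a list of groups, but it is often easy to check.
For example, a connected linear algebraic group over a local field has
any one of the three properties exactly when all its commutators have
relatively compact conjugacy classes (Corollary~\ref{cor:algebraic}).
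The question of Jaworski and Raja has a negative answer
(Section~\ref{sec:compact}).

\begin{theorem}\label{thm:intro-JR}
There is a group $G$ with \textup{(CD2)} having an open normal subgroup
$G_0$ which fails \textup{(CD3)}. In particular, \textup{(CD2)} does not
imply \textup{(CD1)}. One can arrange either of the following:
\begin{enumerate}[(a)]
\item $G$ is totally disconnected and metabelian, and $[G:G_0]=2$;
\item $G$ is a compactly generated Lie group
$(\RR^2\times\TT^4)\rtimes\ZZ^2$.
\end{enumerate}
\end{theorem}

Our method comes from Hoffmann's work on idempotent Keisler measures
\cite[Section~3]{Hof26}. His argument starts from a sandwich identity,
by which a typical element can be inserted into a long product without
changing the outcome. Two different insertions differ by a random
conjugate. When this conjugate is governed by a well-behaved quotient,
it is independent of the outcome and therefore stabilizes it. The
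result is a transfer theorem from $G/N$ and $G/C_G(N)$ to $G$.

We carry out this argument with the limit of a random walk in place of
the idempotent measure. With no assumption on the conjugates, the
comparison of insertions shows that the stabilizer of a typical limit
point is attracting. This is one half of Theorem~\ref{thm:intro-main}.
When conjugation on $N$ factors through a compact group, the full
argument gives a transfer theorem (Theorem~\ref{thm:transfer}), which
supplies the positive statements in Corollary~\ref{cor:algebraic} and
Theorem~\ref{thm:intro-JR}.

The other half of Theorem~\ref{thm:intro-main} builds a measure from an
attracting subgroup. It uses the switching elements and record times of
\cite{FHTV19}. We switch relative to an arbitrary closed subgroup, and
we split each atom repeatedly so that only products without repeated
letters have to be controlled. Unlike those of \cite{FHTV19,BF26}, our
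measures are not claimed to be symmetric.

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:quotients}
develops the insertion argument. Section~\ref{sec:general} proves
Theorem~\ref{thm:intro-main} and its first consequences.
Section~\ref{sec:compact} treats compact kernels and proves
Theorem~\ref{thm:intro-JR}. Appendix~\ref{sec:appendix} shows that (CD3)
does not imply (CD2), so the three properties are pairwise different.

\section{Preliminaries}\label{sec:prelim}
All groups are locally compact and second countable, and all measures
are Borel probability measures. Second countability costs little: a
Radon probability measure $\mu$ on any locally compact group is
Choquet--Deny if and only if its projections to the second countable
quotients of $G_\mu$ are. This follows from
\cite[Lemmas~3.1 and~4.1]{JR07} and the Kakutani--Kodaira theorem.

A \emph{$G$-flow} is a compact Hausdorff space with a continuous action
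of $G$. Given $\mu$, let $g_1,g_2,\ldots$ be independent with law $\mu$,
and put $X_0=1$ and $X_n=g_1\cdots g_n$.

\subsection{The flow of a harmonic function}
We recall a standard construction going back to \cite{Fur63}. The group
$G$ acts on functions by $(gf)(x)=f(xg)$. Call a harmonic function $f$
\emph{uniform} if $\sup_x|f(ux)-f(x)|\to0$ as $u\to1$. If $f$ is
harmonic and $\phi\in C_c(G)$, then $x\mapsto\int\phi(u)f(ux)\,du$ is
harmonic and uniform, where $du$ is a right Haar measure. These
functions approximate $f$ pointwise. Hence $\mu$ is Choquet--Deny if
and only if $G_\mu$ fixes every uniform harmonic function.

Fix a uniform harmonic function $f$. Let $Y$ be the closure of $Gf$ for
locally uniform convergence. The family $Gf$ is bounded and
equicontinuous, so $Y$ is a metrizable $G$-flow. Fix a compatible metric
$d$ on $Y$. For each $x$, the sequence $f(xX_n)$ is a bounded
martingale. By equicontinuity and separability, the limit
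$$\Phi=\lim_{n\to\infty}X_nf\in Y$$
exists almost surely. Let $\nu$ be its law. Then
\begin{equation}\label{eq:barycentre}
f(x)=\int_Y z(x)\,d\nu(z)\qquad(x\in G).
\end{equation}
In particular, an element of $G$ which fixes $\nu$-almost every point
of $Y$ fixes $f$.

We have $\Phi=X_n\Phi_n$, where $\Phi_n=\lim_m g_{n+1}\cdots g_mf$ has
law $\nu$ and is independent of $g_1,\ldots,g_n$. So $\mu*\nu=\nu$. For
real $\psi\in C(Y)$, the function $f_\psi(g)=\int\psi(gz)\,d\nu(z)$ is
therefore harmonic, and
\begin{equation}\label{eq:martingale}
f_\psi(X_n)=\EE[\psi(\Phi)\mid g_1,\ldots,g_n]\longrightarrow\psi(\Phi)
\quad\text{almost surely}.
\end{equation}
Thus $X_n\nu\to\delta_\Phi$ weakly, almost surely. The symbols
$Y,d,\Phi,\nu,f_\psi$ keep this meaning whenever $\mu$ and $f$ are given.

\subsection{Three classical facts}

\begin{fact}[\cite{KI40}]\label{fact:KI}
For a measure $\theta$ on a compact group $L$, the averages
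$\frac1n\sum_{j=1}^n\theta^{*j}$ converge weakly to the normalized Haar
measure of $L_\theta$.
\end{fact}

\begin{fact}[\cite{HS55}]\label{fact:HS}
A measurable function of an independent identically distributed
sequence, with values in a Polish space, is almost surely constant if
it is almost surely unchanged by each finite permutation of the sequence.
\end{fact}

An action by automorphisms on a compact abelian group is \emph{ergodic}
if every nontrivial character has an infinite orbit.

\begin{fact}\label{fact:ergodic}
If a group acts ergodically on a compact abelian group $T$, then for
every $r$ the points with dense diagonal orbit form a dense subset of $T^r$.
\end{fact}

Indeed, the diagonal action is again ergodic. The Fourier coefficients
of an invariant open set are square summable and constant on orbits, so
a nonempty invariant open set has full Haar measure. Applying this to
the saturations of the sets in a countable base shows that almost every
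orbit is dense.

\section{The Choquet--Deny property under quotients}\label{sec:quotients}
In the three lemmas below, $\mu$ is a measure on $G$ and $f$ is a uniform
harmonic function. They correspond to Lemmas~3.1, 3.2 and~3.4 of
\cite{Hof26}. Put
$$\Delta_n(h)=\EE\int_Y d(X_nhz,\Phi)\,d\nu(z),\qquad
I=\{h\in G_\mu:\Delta_n(h)\to0\}.$$
Each $\Delta_n$ is continuous, so $I$ is Borel. It consists of the
elements which can be inserted between a long initial segment of the
walk and an independent continuation without moving the limit. The first
lemma is our sandwich identity. The estimate in its proof is classical;
see \cite{GR85}.

\begin{lemma}\label{lem:sandwich}
For every $k\geq0$, we have $\mu^{*k}(I)=1$.
\end{lemma}

\begin{proof}
Let $\psi\in C(Y)$ be real, and put $M_n=f_\psi(X_n)$. Martingale
increments are orthogonal, so
$$\int_G\sum_{n\geq0}\EE\,|f_\psi(X_nh)-f_\psi(X_n)|^2\,d\mu^{*k}(h)
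=\sum_{n\geq0}\bigl(\EE M_{n+k}^2-\EE M_n^2\bigr)\leq k\|\psi\|_\infty^2.$$
Apply this to a countable dense set of functions $\psi$ and use
\eqref{eq:martingale}. For $\mu^{*k}$-almost every $h$, we obtain
$X_nh\nu\to\delta_\Phi$ almost surely. Dominated convergence gives
$\Delta_n(h)\to0$.
\end{proof}

\begin{lemma}\label{lem:independence}
Let $\rho:G\to L$ be a continuous homomorphism to a compact group, and
let $m$ be the normalized Haar measure of $\overline{\rho(G_\mu)}$. For
every $\Psi\in C(L\times Y)$,
$$\frac1n\sum_{j=1}^n\EE\,\Psi(\rho(X_j),\Phi)\longrightarrow
\int\Psi\,d(m\otimes\nu).$$
\end{lemma}

\begin{proof}
Fix $k$. For $j>k$, write $\rho(X_j)=\rho(X_k)\rho(g_{k+1}\cdots g_j)$
and condition on $X_k$. Fact~\ref{fact:KI} and the invariance of $m$ give
$$\frac1n\sum_{j=1}^n\EE\,\Psi(\rho(X_j),X_kf)\longrightarrow
\EE\int\Psi(l,X_kf)\,dm(l).$$
Replacing $X_kf$ by $\Phi$ changes either side by at most
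$\EE\sup_l|\Psi(l,X_kf)-\Psi(l,\Phi)|$. This tends to $0$ as $k\to\infty$.
\end{proof}

Let $N\trianglelefteq G$ be closed. We say that $G$ \emph{acts on $N$
through a compact group} if there are a continuous homomorphism
$\rho:G\to L$ to a compact group and a continuous action of $L$ on $N$
such that $gag^{-1}=\rho(g)\cdot a$ for all $g\in G$ and $a\in N$.

\begin{lemma}\label{lem:cancellation}
Suppose that $G$ acts on $N$ through a compact group. If $h,h'\in I$
have the same image in $G/N$, then $hf=h'f$.
\end{lemma}

\begin{proof}
Write $h'=ah$ with $a\in N$, and put
$a_n=X_naX_n^{-1}=\rho(X_n)\cdot a$. Since $X_nh'=a_nX_nh$, for every
$z\in Y$ we have
$$d(a_n\Phi,\Phi)\leq d(a_n\Phi,a_nX_nhz)+d(X_nh'z,\Phi).$$
The elements $a_n$ lie in the compact set $L\cdot a$, which acts
uniformly equicontinuously on $Y$. Integrate over $z$ and take
expectations. As $h,h'\in I$, we get $\EE\,d(a_n\Phi,\Phi)\to0$.
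Lemma~\ref{lem:independence} now gives
$$\iint d\bigl((l\cdot a)z,z\bigr)\,dm(l)\,d\nu(z)=0.$$
By continuity, $l\cdot a$ fixes $\supp(\nu)$ pointwise for every
$l\in\overline{\rho(G_\mu)}$. For $l=\rho(h)^{-1}$ this element is
$h^{-1}h'$, which therefore fixes $f$ by \eqref{eq:barycentre}.
\end{proof}

\begin{theorem}\label{thm:transfer}
Let $N\trianglelefteq G$ be closed. If $G/N$ is abelian and $G$ acts on
$N$ through a compact group, then $G$ has \textup{(CD1)}.
\end{theorem}

\begin{proof}
Let $\mu$ be a measure and $f$ a uniform harmonic function. For a
permutation $\pi$ of $\{1,\ldots,n\}$, the products $X_n$ and
$g_{\pi(1)}\cdots g_{\pi(n)}$ agree modulo $N$. Almost surely both lie
in $I$, by Lemma~\ref{lem:sandwich}. Lemma~\ref{lem:cancellation} then
gives $X_nf=g_{\pi(1)}\cdots g_{\pi(n)}f$. Hence $\Phi$ is almost surely
unchanged by each finite permutation of the steps. By
Fact~\ref{fact:HS} and \eqref{eq:barycentre}, we have $\nu=\delta_f$.
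Since $\mu*\nu=\nu$, the closed subgroup $\stab(f)$ contains
$\supp(\mu)$, and hence $G_\mu$.
\end{proof}

For central $N$, this is the theorem of Guivarc'h mentioned above.

\section{The Choquet--Deny property for arbitrary groups}\label{sec:general}
Let $E\subseteq G$ be a closed submonoid. A point $z$ of a $G$-flow is
\emph{$E$-attracting} if, for every $r\geq1$ and every neighbourhood $V$
of $z$, there is a dense set of $y\in E^r$ for which some $b\in E$
satisfies $b\,\Pi(y)z\subseteq V$.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}[(i)]
\item Some measure with support $E$ is not Choquet--Deny.
\item Some measure $\mu$ with $E_\mu=E$ is not Choquet--Deny.
\item Some $G$-flow has an $E$-attracting point which is not fixed by $E$.
\item Some $E$-attracting subgroup of $G$ does not contain $E$.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is trivial. The next three lemmas
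prove the remaining implications in order.

\subsection{From a measure to a subgroup}

\begin{lemma}\label{lem:point}
Suppose that $E_\mu=E$ and that $\mu$ is not Choquet--Deny. Then some
$G$-flow has an $E$-attracting point which is not fixed by $E$.
\end{lemma}

\begin{proof}
Choose a uniform harmonic function $f$ which is not fixed by $G_\mu$,
and hence not by $E$. By \eqref{eq:barycentre}, the points of $Y$ not
fixed by $E$ form a set of positive $\nu$-measure. It suffices to show
that $\nu$-almost every point is $E$-attracting.

The measure $\lambda=\sum_{k\geq0}2^{-k-1}\mu^{*k}$ has support $E$. If
$y$ has law $\lambda^{\otimes r}$, then a product of $k$ distinct
coordinates of $y$ has law $\lambda^{*k}$, which is a convex combination
of convolution powers of $\mu$. By Lemma~\ref{lem:sandwich},
$\Pi(y)\subseteq I$ almost surely. So there is a countable dense set
$D_r\subseteq E^r$ such that $\Pi(y)\subseteq I$ for all $y\in D_r$. Let
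$Q$ be the union of these sets $\Pi(y)$, over all $r$ and all $y\in D_r$.

Since $Q$ is a countable subset of $I$, there is a sequence
$n_j\to\infty$ with $\sum_j\Delta_{n_j}(h)<\infty$ for every $h\in Q$.
By Fubini's theorem, $\nu$-almost every $z$ has the following property:
almost surely,
\begin{equation}\label{eq:contraction}
X_{n_j}hz\longrightarrow\Phi\qquad\text{for all }h\in Q.
\end{equation}
Take such a point $z\in\supp(\nu)$, an open neighbourhood $V$ of $z$,
and $y\in D_r$. The event $\Phi\in V$ has positive probability. Hence
some trajectory stays in $E$, satisfies \eqref{eq:contraction}, and has
$\Phi\in V$. Along it, $b=X_{n_j}$ satisfies $b\,\Pi(y)z\subseteq V$ for
all large $j$.
\end{proof}

\begin{lemma}\label{lem:stabilizer}
The stabilizer of an $E$-attracting point is an $E$-attracting subgroup.
\end{lemma}

\begin{proof}
Let $z$ be the point, put $H=\stab(z)$, and let $K\subseteq G\setminus H$
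be compact. Since $z$ lies outside the compact set $Kz$, it has a
neighbourhood $V$ with $KV\cap V=\emptyset$. Suppose that
$b\,\Pi(y)z\subseteq V$, and put $F=\{1\}\cup b\,\Pi(y)$. For $u,v\in F$
and $h\in H$, the element $uhv^{-1}$ sends $vz\in V$ to $uz\in V$. So it
does not belong to $K$.
\end{proof}

\subsection{From a subgroup to a measure}

\begin{lemma}\label{lem:measure}
If some $E$-attracting subgroup $H$ does not contain $E$, then some
measure with support $E$ is not Choquet--Deny.
\end{lemma}

\begin{proof}
Fix $a\in E\setminus H$ and a compatible right-invariant metric $D$ on
$G$. Choose $\varepsilon>0$ so small that the ball
$K_0=\{g:D(g,a)\leq\varepsilon\}$ is compact and disjoint from $H$. We
construct a walk which, with probability at least $2/3$, stays in a set
$B$ satisfying $BHB^{-1}\cap K_0=\emptyset$.

\smallskip
\emph{Step 1: labels.} For $k\geq1$, put $q_k=1/(k+12)$. Let $\ell$ be a
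random positive integer, the \emph{level}, with
$\PP(\ell\geq k)=12/(k+11)$. Then $\PP(\ell=k\mid\ell\geq k)=q_k$. In a
sequence of independent copies of $\ell$, let $\tau_k$ be the first
index at which the level is at least $k$. We have $\tau_1=1$, and almost
surely the $\tau_k$ are finite and tend to infinity. Choose positive
integers $t_k$ and $m_k$ with
$$\PP(\tau_{k+1}>t_k)\leq q_k^2,\qquad m_k\geq t_k^2/q_k^2.$$

A random \emph{label} is a sequence $(\ell,e,\omega_1,\omega_2,\ldots)$.
Given $\ell$, the bit $e$ equals $1$ with probability $q_\ell$ and $0$
otherwise. The \emph{digits} $\omega_k$ are uniform on
$\{1,\ldots,m_k\}$, independent of each other and of $(\ell,e)$. Take a
sequence of independent labels. For each $k$, each of the following
events has probability at most $q_k^2$:
\begin{enumerate}[(1)]
\item the first two labels of level at least $k$ both have level $k$;
\item the label with index $\tau_k$ has $(\ell,e)=(k,1)$;
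\item $\tau_{k+1}>t_k$;
\item two of the first $t_k$ labels have the same $k$th digit.
\end{enumerate}
Let $\Omega$ be the event that none of these occurs for any $k$. Since
$\sum_kq_k^2<1/12$, we have $\PP(\Omega)>2/3$.

For $k\geq\ell$, the \emph{node of stage $k$} of a label is the tuple
$(\ell,e,\omega_{\ell+1},\ldots,\omega_k)$. Let $J_k$ be the finite set
of possible nodes of stage $k$ with $\ell<k$. Deleting the last digit of
$s\in J_k$ gives a node $s^-$ of stage $k-1$. The only other nodes of
stage $k$ are $(k,0)$ and $(k,1)$.

\smallskip
\emph{Step 2: cells.} Let $O_1,O_2,\ldots$ list a base of nonempty open
subsets of $E$, with repetitions allowed. To each node $s$ of stage $k$
we assign a compact \emph{cell} $C_s\subseteq E$, of diameter at most
$1/k$ and with nonempty interior in $E$. We require
$C_s\subseteq C_{s^-}$ for $s\in J_k$, and $C_{(k,1)}\subseteq O_k$.
Different cells may overlap. Put
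$$F_k=\{1\}\cup\bigcup C_{(k,0)}C_{s_1}\cdots C_{s_p},\qquad
B_0=\{1\},\qquad B_k=B_{k-1}F_k,$$
where the union is over all $p\geq0$ and all pairwise distinct
$s_1,\ldots,s_p\in J_k$. These sets are compact. We also require
\begin{equation}\label{eq:safe}
B_k^{-1}K_0B_k\cap H=\emptyset .
\end{equation}

Condition \eqref{eq:safe} holds for $k=0$. Suppose that stage $k-1$ is
complete, so that $K=B_{k-1}^{-1}K_0B_{k-1}$ is a compact subset of
$G\setminus H$. By Definition~\ref{def:attracting}, there are $b\in E$
and $y=(y_s)_{s\in J_k}$, with each $y_s$ in the interior of $C_{s^-}$
relative to $E$, such that $F=\{1\}\cup b\,\Pi(y)$ satisfies
$$F^{-1}KF\cap H=\emptyset.$$
(For $k=1$ the tuple is empty, and we take $b=1$.) As $K$ is compact and
$H$ is closed, the same holds with $F$ replaced by some open set
$F'\supseteq F$. Let $C_s$ and $C_{(k,0)}$ be compact neighbourhoods in
$E$ of $y_s$ and $b$. If they are small enough, they meet the
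requirements on cells and $F_k\subseteq F'$. This gives \eqref{eq:safe}.
Finally, choose any cell $C_{(k,1)}\subseteq O_k$.

\smallskip
\emph{Step 3: the walk.} The cells of the successive nodes of a label
decrease to a single point of $E$, which is a Borel function of the
label. Let $\mu$ be its law. Since $\mu(O_k)>0$ for every $k$, the
support of $\mu$ is $E$. We realize the steps $g_n$ as the points
determined by our sequence of labels.

We claim that, on $\Omega$,
$$X_n\in B_k\qquad\text{whenever }0\leq n<\tau_{k+1}.$$
For $k=0$, this says that $X_0=1$. Assume it for $k-1$. If $n<\tau_k$,
then $X_n\in B_{k-1}\subseteq B_k$. Now let $\tau_k\leq n<\tau_{k+1}$.
The label with index $\tau_k$ has level exactly $k$. Since (2) fails,
$g_{\tau_k}\in C_{(k,0)}$. Since (1) fails, the labels with indices
$\tau_k+1,\ldots,n$ have level less than $k$. Since (3) and (4) fail,
their nodes of stage $k$ are pairwise distinct elements of $J_k$. Hence
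$g_{\tau_k}\cdots g_n\in F_k$. As $X_{\tau_k-1}\in B_{k-1}$, the claim
follows. So on $\Omega$ the walk stays in $B=\bigcup_kB_k$.

\smallskip
\emph{Step 4: the harmonic function.} The sets $B_k$ increase. For
$u,v\in B$, condition \eqref{eq:safe} therefore gives
$uv^{-1}\notin K_0$, that is, $D(u,av)>\varepsilon$. Define
$$\phi(x)=\min\{\varepsilon,D(x,B)\},\qquad
f(x)=\EE\,\limsup_{n\to\infty}\phi(xX_n).$$
Right invariance of $D$ gives $|f(x)-f(x')|\leq D(x,x')$. Conditioning
on $g_1$ shows that $f$ is harmonic. On $\Omega$ we have $\phi(X_n)=0$
and $\phi(aX_n)=\varepsilon$ for all $n$. Thus $f(1)\leq\varepsilon/3$
and $f(a)\geq2\varepsilon/3$. Since $a\in\supp(\mu)$, the measure $\mu$
is not Choquet--Deny.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}, and with it that of
Theorem~\ref{thm:intro-main}.

\subsection{Consequences}

\begin{remark}\label{rem:discrete}
For a countable group $G$ and $E=G$, we recover the criterion of
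\cite{Jaw04,FHTV19}. Here density means that every tuple $y$ is allowed.

Suppose that $H$ is normal and $G/H$ is ICC. Given $y$ and a finite
$K\subseteq G\setminus H$, the unsuitable elements $b$ lie, modulo $H$,
in finitely many cosets of centralizers of nontrivial elements and of
the trivial subgroup. These subgroups have infinite index, so their
cosets do not cover $G/H$ \cite{Neu54}. Hence $H$ is $G$-attracting.

Conversely, let $H$ be proper and $G$-attracting, with normal core
$H_0$. Suppose that $cH_0$ has a finite conjugacy class, with
representatives $y_1,\ldots,y_r$. For every $b$, each conjugate $c'$ of
$c$ lies in some $by_iHb^{-1}\subseteq FHF^{-1}$. If $c'\notin H$, then
$K=\{c'\}$ contradicts Definition~\ref{def:attracting}. Thus $c\in H_0$,
and $G/H_0$ is ICC.
\end{remark}

A flow is \emph{proximal} if the orbit closure of every pair of points
meets the diagonal. A group is \emph{strongly amenable} if its minimal
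proximal flows are trivial \cite{Gla76}.

\begin{cor}\label{cor:strong}
Every group with \textup{(CD3)} is strongly amenable.
\end{cor}

\begin{proof}
In a proximal flow, induction on the number of points shows that the
orbit closure of any finite tuple meets the diagonal. If the flow is
also minimal, any finite set can thus be moved into any nonempty open
set. So every point is $G$-attracting. By (CD3) and
Theorem~\ref{thm:main}, every point is fixed, and the flow is trivial.
\end{proof}

For countable groups, this was known by comparing two separate
classifications \cite{FHTV19,FTV19}. The proof above passes directly from
the flow to the measure.

The next result is stated for all local fields. Over $\RR$ and $\CC$ it
lies essentially within the scope of \cite{BF26}, and its interest is in
the non-archimedean case.

\begin{cor}[Algebraic groups]\label{cor:algebraic}
Let $\mathbf G$ be a smooth connected linear algebraic group over a local
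field $k$ of any characteristic, and let $G=\mathbf G(k)$. Each of
\textup{(CD1)}, \textup{(CD2)} and \textup{(CD3)} holds if and only if
every commutator in $G$ has a relatively compact conjugacy class.
\end{cor}

\begin{proof}
Embed $\mathbf G$ in some $\mathrm{SL}_n$, so that $G$ is closed in the
matrix algebra $M=M_n(k)$. The matrices with bounded orbit under
conjugation by $G$ form an invariant linear subspace $M_0$. Thus
$N=G\cap M_0$ is a closed normal subgroup, consisting of the elements
with relatively compact conjugacy class. The image of $G$ in
$\mathrm{GL}(M_0)$ is a bounded group. Its closure is compact and
preserves $N$. If all commutators lie in $N$, then
Theorem~\ref{thm:transfer} gives (CD1).

Otherwise, there are a commutator $c=ghg^{-1}h^{-1}$ and elements
$b_j\in G$ with $b_jcb_j^{-1}\to\infty$. In particular, $b_j\to\infty$.
Fix a nonprincipal ultrafilter $\mathcal U$ on the indices. The set
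$$M_1=\{v\in M:\lim\nolimits_{\mathcal U}\|b_jvb_j^{-1}\|<\infty\}$$
is a linear subspace which does not contain $c$.

Let $w,w'$ be distinct words in the letters $1,\ldots,r$, each without
repeated letters. The map $y\mapsto w(y)w'(y)^{-1}$ on $G^r$ takes the
value $c$. Indeed, if some letter occurs in only one of the words, give
it the value $c^{\pm1}$. If not, two letters occur in opposite orders,
and we give them the values $g$ and $h$. In both cases, all other
letters receive the value $1$. So the condition
$w(y)w'(y)^{-1}\in M_1$ defines a proper Zariski closed subset of the
smooth irreducible variety $\mathbf G^r$. Its $k$-points are nowhere
dense in $G^r$, because nonempty open subsets of $G^r$ are Zariski dense
\cite[Section~I.2.5]{Mar91}.

For $y$ outside these finitely many nowhere dense sets, all the elements
$b_jw(y)w'(y)^{-1}b_j^{-1}$ with $w\neq w'$ tend to infinity along
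$\mathcal U$. So do all the elements $(b_jw(y))^{\pm1}$. Hence the
trivial subgroup is $G$-attracting, and (CD3) fails by
Theorem~\ref{thm:main}.
\end{proof}

For instance, the group of upper unitriangular $4\times4$ matrices over
$\mathbb Q_p$ fails (CD3). Nilpotent groups are strongly amenable
\cite{Gla76}, so Corollary~\ref{cor:strong} has no converse, even for
totally disconnected groups.

\section{The Choquet--Deny property along compact kernels}\label{sec:compact}
We next decide when (CD2) lifts through a compact abelian kernel $T$,
under hypotheses on $G/T$ and $G/C_G(T)$. Note that if $TH=G$ for a
subgroup $H$, then $T\cap H$ is normal in $G$.

\begin{theorem}\label{thm:compact}
Let $T\trianglelefteq G$ be compact and abelian. Suppose that $G/T$ has
\textup{(CD2)} and that $G/C_G(T)$ is abelian. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ fails \textup{(CD3)}.
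\item $G$ fails \textup{(CD2)}.
\item There is a proper closed subgroup $H$ with $TH=G$ which acts
ergodically on $T/(T\cap H)$ by conjugation.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii), and choose an adapted measure
$\mu$ with a nonconstant uniform harmonic function $f$. If
$\psi\in C(Y)$ is $T$-invariant, then $f_\psi$ descends to a harmonic
function for an adapted measure on $G/T$. So $f_\psi$ is constant, and
$\psi(\Phi)$ is almost surely constant by \eqref{eq:martingale}.
Countably many such $\psi$ separate the $T$-orbits, since $Y/T$ is
compact and metrizable. Hence $\nu$ concentrates on a single $T$-orbit
$O$. For $g\in G$, the value of $\psi$ on the $T$-orbit $gO$ is
$f_\psi(g)=f_\psi(1)$. Therefore $gO=O$.

Fix $z\in O$ and put $H=\stab(z)$. Then $TH=G$. If $H=G$, then $O=\{z\}$,
and $G$ fixes $f$ by \eqref{eq:barycentre}. So $H$ is proper. Let $\Xi$
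be a finite orbit of characters of $T/(T\cap H)$. The formula
$$d'(tz,t'z)=\sum_{\xi\in\Xi}|\xi(t)-\xi(t')|\qquad(t,t'\in T)$$
defines a continuous pseudometric on $O$. It is invariant under $T$ and
under $H$, and hence under $G$. Since $X_n\nu\to\delta_\Phi$,
$$\int d'\,d(\nu\otimes\nu)=\int d'\,d(X_n\nu\otimes X_n\nu)\longrightarrow0.$$
Thus $\nu$ concentrates on one class $O'$ of the closed equivalence
relation $d'=0$. The group $G$ permutes these classes and
$\mu*\nu=\nu$, so $\mu$-almost every element preserves $O'$. As $\mu$ is
adapted, all of $G$ preserves $O'$. Hence $O'=O$, and $\Xi$ consists of
the trivial character. This proves (iii).

Assume (iii). Identify the flow $G/H$ with $\bar T=T/(T\cap H)$, written
additively. For $t\in T$ and $h\in H$, the element $th$ acts by
$x\mapsto\bar t+h\cdot x$, where the dot denotes conjugation. The point
$0$ is not fixed by $G$. We show that it is $G$-attracting.

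Consider the tuples $y=(t_1h_1,\ldots,t_rh_r)$ such that
$(\bar t_1,\ldots,\bar t_r)$ has a dense $H$-orbit in $\bar T^r$. By
Fact~\ref{fact:ergodic}, they are dense in $G^r$. For such a tuple,
choose $b_j\in H$ with $b_j\cdot\bar t_i\to0$ for all $i$. Each point of
$\Pi(y)0$ is a finite sum of terms $h\cdot\bar t_i$ with $h\in H$. Since
$G/C_G(T)$ is abelian,
$$b_j\cdot(h\cdot\bar t_i)=h\cdot(b_j\cdot\bar t_i)\longrightarrow0.$$
So $b_j\Pi(y)0$ eventually lies in any given neighbourhood of $0$.
Theorem~\ref{thm:main} gives (i).
\end{proof}

\begin{remark}\label{rem:nonnormal}
Let $G=T\rtimes\ZZ$, where $T=\TT^2$ and the generator $\alpha$ acts by a
hyperbolic matrix. By Theorem~\ref{thm:compact}, $G$ fails (CD3). Yet no
proper normal subgroup $H$ is $G$-attracting. Indeed, the coset
$K=T\alpha$ is compact, open and invariant under conjugation. Taking
$y_1\in K$ in Definition~\ref{def:attracting} shows that $H$ must meet
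$K$. If $H$ is normal, it then contains $(\alpha-1)T=T$, and so $H=G$.
\end{remark}

For Theorem~\ref{thm:intro-JR}, we start from a split extension
satisfying (iii) and adjoin one automorphism which leaves $T$ with no
proper closed supplement.

\begin{lemma}\label{lem:shear}
Let $T$ be a nontrivial compact abelian group, $A$ an abelian group, and
$\iota:A\to T$ a continuous homomorphism with dense image. Let
$\ZZ=\langle\alpha\rangle$ act on $A$ and $T$ by automorphisms, with
$\iota\alpha=\alpha\iota$. Suppose that the action on $T$ is ergodic and
that the action on $A$ factors through a continuous action of a compact
group. Let $C$ be the discrete cyclic group generated by the automorphism
$$\sigma(a,t)=(a,t+\iota(a))$$
of $A\times T$, which commutes with $\alpha$. Put
$$G=(A\times T)\rtimes(\ZZ\times C),\qquad G_0=(A\times T)\rtimes\ZZ.$$
Then $G$ has \textup{(CD2)} and $G_0$ fails \textup{(CD3)}.
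\end{lemma}

\begin{proof}
The quotients $G_0/T=A\rtimes\ZZ$ and $G/T=(A\rtimes\ZZ)\times C$ have
(CD1), by Theorem~\ref{thm:transfer} with $N=A$. Both $A\times T$ and
$\sigma$ centralize $T$. So Theorem~\ref{thm:compact} applies to $G$ and
to $G_0$.

In $G_0$, the subgroup $H=A\rtimes\ZZ$ satisfies condition (iii) of that
theorem. Hence $G_0$ fails (CD3).

Now let $H\leq G$ be closed, with $TH=G$. It contains an element
$u=(0,t')\sigma$. For each $a\in A$, it also contains an element
$v=(a,t)$. Since $A\times T$ is abelian,
$$uvu^{-1}v^{-1}=\sigma(a,t)-(a,t)=(0,\iota(a)).$$
These elements are dense in $T$. So $T\subseteq H$ and $H=G$. Thus
condition (iii) fails in $G$, and $G$ has (CD2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-JR}]
We apply Lemma~\ref{lem:shear} twice.

(a) Let $T=(\ZZ/2\ZZ)^{\ZZ}$, and let $\alpha$ be the shift, which is
ergodic. Let $A$ be the countable group of periodic sequences, with the
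discrete topology. The inclusion $\iota:A\to T$ has dense image. Every
$\alpha$-orbit in $A$ is finite, so the action on $A$ extends
continuously to the profinite completion of $\ZZ$. Finally, $\sigma$ has
order two, so $[G:G_0]=2$.

(b) Let $\alpha\in\mathrm{SL}_4(\ZZ)$ be the companion matrix of
$$x^4-x^3-x^2-x+1,$$
acting on $T=\RR^4/\ZZ^4$. This polynomial is irreducible modulo $2$, and
hence over $\mathbb Q$. Its roots satisfy $x+x^{-1}=(1\pm\sqrt{13})/2$.
So two roots are real, one of them greater than $1$, and the other two
are non-real of modulus one. By irreducibility, none is a root of unity,
and $\alpha$ is ergodic. Let $A\subseteq\RR^4$ be the invariant plane
belonging to the non-real roots. On $A$, the map $\alpha$ is conjugate to
a rotation. Let $\iota:A\to T$ be the projection. The closure of
$\iota(A)$ is a nontrivial invariant subtorus, so it corresponds to a
nonzero invariant subspace of $\mathbb Q^4$. By irreducibility, it is all
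of $T$. Here $\sigma$ has infinite order.

In both cases, $G_0$ is open and normal in $G$ and carries a fully
supported measure with a nonconstant harmonic function. Extending this
function by zero gives a harmonic function on $G$ which is not constant
on $G_0$. So $G$ fails (CD1).
\end{proof}

\appendix

\section{A counterexample for non-degenerate measures}\label{sec:appendix}
Let $N=\CC\times\RR$ be the Heisenberg group, with multiplication
$$(v,s)(v',s')=\bigl(v+v',\,s+s'+\tfrac12\operatorname{Im}(\bar vv')\bigr)$$
and centre $Z=\{0\}\times\RR$. Fix $\zeta\in\CC$ of modulus one which is
not a root of unity. Let $G=N\rtimes\ZZ$, where the generator $\alpha$
acts by $(v,s)\mapsto(\zeta v,s)$, and let $\chi:G\to\ZZ$ be the
projection.

\begin{theorem}\label{thm:appendix}
The group $G$ has \textup{(CD3)} but not \textup{(CD2)}.
\end{theorem}

\begin{proof}
Let $\mu$ be non-degenerate and $f$ a uniform harmonic function. The
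measure $\lambda=\sum_{k\geq0}2^{-k-1}\mu^{*k}$ has full support. By
Lemma~\ref{lem:sandwich}, both $gh$ and $hg$ lie in $I$ for
$\lambda\otimes\lambda$-almost every pair $(g,h)$. Since $N$ is open,
such pairs are dense in $N^2$. For these pairs,
Lemma~\ref{lem:cancellation}, applied to the central subgroup $Z$, shows
that $(hg)^{-1}gh$ fixes $f$. These commutators are dense in $Z$. So $f$
descends to $G/Z=\CC\rtimes\ZZ$, and it is constant by
Theorem~\ref{thm:transfer}. This proves (CD3).

The closed submonoid $E=\{1\}\cup\{g:\chi(g)>0\}$ generates $G$ as a
group. By Theorem~\ref{thm:main}, it remains to show that the trivial
subgroup is $E$-attracting. Coordinates equal to $1$ do not affect
$\Pi(y)$, so we consider tuples $y_i=(v_i,s_i)\alpha^{n_i}$ with fixed
exponents $n_i>0$. For a word $w=i_1\cdots i_k$ without repeated letters,
the $\CC$-coordinate of $w(y)$ is
$$\sum_{j=1}^k\zeta^{\,n_{i_1}+\cdots+n_{i_{j-1}}}\,v_{i_j}.$$
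The exponents increase strictly along the word, so this linear form in
$v_1,\ldots,v_r$ determines $w$. Hence, if $(v_1,\ldots,v_r)$ avoids
finitely many hyperplanes, then $w(y)w'(y)^{-1}\notin Z$ whenever
$w\neq w'$.

Fix such a tuple, and let $c=(v,s)\alpha^n$ be one of these finitely many
quotients. Conjugate $c$ by $(ju,0)$, where $u\in\CC\setminus\{0\}$ and
$j\to\infty$. If $n\neq0$, the $\CC$-coordinate becomes
$v+j(1-\zeta^n)u$. If $n=0$, then $v\neq0$, and the central coordinate
becomes $s+j\operatorname{Im}(\bar uv)$. For $u$ outside finitely many
real lines, all these conjugates tend to infinity. Put
$b_j=\alpha\,(ju,0)\in E$. Then $b_j\to\infty$ and
$b_jcb_j^{-1}\to\infty$ for each $c$. So, for any compact
$K\subseteq G\setminus\{1\}$, the set $F=\{1\}\cup b_j\Pi(y)$ satisfies
$FF^{-1}\cap K=\emptyset$ for all large $j$.
\end{proof}

\end{document}
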